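\documentclass{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{exm}[subsection]{Example}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\title[Crystallization of vortices along the boundary]
{Crystallization of Ginzburg--Landau vortices along the boundary
for Dirichlet data of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be any smooth map of degree one from the boundary of a smooth,
simply connected planar domain to the circle.  We find, up to an error
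$o(d)$, the minimum of the Bethuel--Brezis--H\'elein renormalized
energy for the boundary condition $g^d$.  In a minimizing
configuration, all but $o(d)$ of the $d$ vortices form a single,
locally periodic row at distance of order $1/d$ from the boundary.
The spacing and the height of the row are explicit in terms of $g$ and
an equilibrium measure.  If the phase of $g$ is monotone, the ratio of
height to spacing is $(\log 3)/4\pi$.
\end{abstract}
\maketitle

\section{Introduction} \label{sec:intro}

Let $\Omega\subset\C$ be a bounded, simply connected domain with
smooth boundary, let $\T$ be the unit circle, and let
$g:\partial\Omega\to\T$ be a smooth map of degree one.  For a
$d$-tuple $b=(b_1,\dots,b_d)$ of distinct points of $\Omega$, there is
a unique map
\[
u_b(z)=e^{ih(z)}\prod_{j=1}^d\frac{z-b_j}{|z-b_j|},
\]
with $h$ harmonic in $\Omega$ and smooth up to the boundary, which
equals $g^d$ on $\partial\Omega$.  The ``renormalized energy''
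\begin{equation} \label{eqn:W}
W_d(b)=\lim_{r\to0}\Bigl(\frac12\int_{\Omega\setminus\bigcup_j
\{|z-b_j|\le r\}}|\nabla u_b|^2-\pi d\log\frac1r\Bigr)
\end{equation}
was introduced by Bethuel, Brezis and H\'elein \cite{BBH}.  Its
minimizers locate the vortices of the Ginzburg--Landau model, see
Theorem \ref{thm:BBH} below.  How they are arranged when the degree is
large is a question going back to the open problems at the end of
\cite{BBH}.  We answer it, on the scale of the distance between
neighboring vortices, for all $\Omega$ and $g$ as above.

The answer is expressed through logarithmic potential theory on $\T$.
Fix a conformal map $\psi$ of the unit disk $\D$ onto $\Omega$.  It
extends to a diffeomorphism of the closures.  Write
$g(\psi(e^{i\theta}))=e^{i\varphi(\theta)}$, and set
\[
m=\varphi',\qquad \la=\frac{d\theta}{2\pi},\qquad \mu=m\la .
\]
The measure $\mu$ has mass one, but it need not be positive.  The
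logarithmic energy of a real measure $\eta$ on $\T$ is
\[
I(\eta)=\iint\log\frac1{|x-x'|}\,d\eta(x)\,d\eta(x')
=\sum_{k\ge1}\frac{|\hat\eta(k)|^2}{k}.
\]
Let $\sigma$ be the probability measure on $\T$ that minimizes
$I(\sigma-\mu)$.  We show in Section \ref{sec:equilibrium} that
$\sigma=\rho\la$ with $\rho$ continuous, and that $m\ge\rho$ on the
open set $\Sigma=\{\rho>0\}$.  For $x\in\Sigma$ and $t>0$, put
\[
f(x,t)=(2m-\rho)\,t-\log\bigl(\rho\,(1-e^{-2\rho t})\bigr),
\]
where $m$ and $\rho$ are evaluated at $x$.  This is a strictly convex
function of $t$.  Its minimum point $y$ and its minimum value $f_0$
are
\begin{equation} \label{eqn:y}
y=\frac1{2\rho}\log\frac{2m+\rho}{2m-\rho},\qquad
f_0=(2m-\rho)\,y+\log\frac{2m+\rho}{2\rho^2}.
\end{equation}
Since $0\le(2m-\rho)y\le1$, the function $\rho f_0$ is bounded on
$\Sigma$.

\begin{thm} \label{thm:main}
Let $\Omega$ and $g$ be as above, and let $d\to\infty$.
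\begin{enumerate}
\item \label{item:main1}
The least renormalized energy is
\[
\inf W_d=2\pi I(\sigma-\mu)\,d^2-\pi d\log d
+\pi d\int_\Sigma\bigl(f_0+\log|\psi'|\bigr)\,d\sigma+o(d).
\]
\item \label{item:main2}
For each $d$, let $b$ be a configuration with
$W_d(b)=\inf W_d+o(d)$.  Write $b_j=\psi(e^{-t_j/d}x_j)$ with
$t_j\in(0,\infty]$ and $x_j=e^{i\theta_j}$, where
$\theta_1\le\dots\le\theta_d\le\theta_{d+1}=\theta_1+2\pi$.  Then, for
every $\eps>0$, all but $o(d)$ of the indices $j$ satisfy
\begin{equation} \label{eqn:crystal}
x_j\in\Sigma,\qquad |t_j-y(x_j)|<\eps,\qquad
\Bigl|d\,(\theta_{j+1}-\theta_j)-\frac{2\pi}{\rho(x_j)}\Bigr|<\eps.
\end{equation}
\end{enumerate}
\end{thm}

The link with the Ginzburg--Landau functional is the following
theorem.  It was proved in \cite{BBH} for star-shaped domains, and
Struwe \cite{St} removed that restriction.  Our proofs do not use it.

\begin{thm} \label{thm:BBH}
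Fix $d\ge1$, and let $u_\eps$ minimize
$\int_\Omega\frac12|\nabla u|^2+\frac1{4\eps^2}(1-|u|^2)^2$ among maps
$u:\Omega\to\C$ equal to $g^d$ on $\partial\Omega$.  Every sequence
$\eps\to0$ has a subsequence along which $u_\eps\to u_b$, locally
uniformly away from $b_1,\dots,b_d$, where $b$ minimizes $W_d$.
\end{thm}

Theorem \ref{thm:main} therefore describes the vortices of $u_\eps$
when first $\eps\to0$ and then $d\to\infty$.  Magnified $d$ times
about a typical vortex, they converge to one row of equally spaced
points parallel to the boundary.  If the phase of $g$ is monotone,
then $\rho=m$, the quadratic term vanishes, and
$f_0=\log(3\sqrt3/2m)$.  In this case the distance of the row from the
boundary is $(\log3)/4\pi$ times its spacing, whatever the domain.  If
the phase is not monotone, the row occupies only part of the boundary,
and this ratio varies along it, see Example \ref{exm:GW}.  Theorem
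\ref{thm:main} allows $o(d)$ defects, and we do not decide whether
exact minimizers have any.

The closest earlier work known to us is that of Sandier and Soret
\cite{SaSo}, who proved that the singularities of minimizers go to the
boundary as their number grows.  As far as we know, neither the term
of order $d$ nor the microscopic arrangement had been determined for
general $\Omega$ and $g$.  Expansions of the same shape were obtained
by Sandier and Serfaty for Coulomb gases in the plane \cite{SS1},
where the coefficient of $d$ involves the minimum of an energy over
infinite configurations.  For logarithmic gases on a line, they showed
that the corresponding minimum is attained at a lattice \cite{SS2}.
Here the points move in two dimensions, so staggered rows and several
layers are competitors, and one-dimensional convexity arguments do not
apply.  We exclude these competitors by writing $e^{-W_d/\pi}$ in
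terms of two determinants and applying Hadamard's inequality to each
in a suitable basis.

Section \ref{sec:energy} expresses $W_d$ in terms of Blaschke
products, and contains the first determinant inequality.  In Section
\ref{sec:equilibrium}, we study $\sigma$, remove the leading terms of
the energy, and reduce Theorem \ref{thm:main} to Theorem
\ref{thm:reduced}.  Section \ref{sec:prelim} prepares the second
determinant inequality.  The matching upper and lower bounds are
proved in Section \ref{sec:proof}.  Constants, including implied ones,
never depend on $d$.

\section{Renormalized energy and Blaschke products} \label{sec:energy}

For $t>0$, let $P_t$ be the operator on $\T$ which multiplies the
$k$-th Fourier coefficient by $e^{-t|k|}$.  Its kernel with respect to
$\la$ is
\begin{equation} \label{eqn:poisson}
p_t(\theta)=\frac{\sinh t}{\cosh t-\cos\theta}
=\sum_{n\in\Z}\frac{2t}{t^2+(\theta+2\pi n)^2}.
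\end{equation}
By Parseval's formula, a real measure $\eta$ of mass zero satisfies
\begin{equation} \label{eqn:parseval}
I(\eta)=\int_0^\infty\|P_t\eta\|_{L^2(\la)}^2\,dt.
\end{equation}

Let $a=(a_1,\dots,a_d)$ be a tuple of distinct points of $\D$.  It
determines
\begin{enumerate}
\item the Blaschke product $B(z)=\prod_j(z-a_j)/(1-\bar a_jz)$;
\item the measure $\nu_a=|B'|\la$ on $\T$, which is the sum of the
harmonic measures of the $a_j$, so that
$\int x^k\,d\nu_a=\sum_ja_j^k$ for $k\ge0$; and
\item the positive definite matrix $S_a=\bigl(1/(1-a_i\bar a_j)\bigr)$.
\end{enumerate}
Cauchy's determinant formula gives
\begin{equation} \label{eqn:cauchy}
\det S_a=\prod_j\frac1{1-|a_j|^2}\prod_{i\ne j}
\Bigl|\frac{a_i-a_j}{1-a_i\bar a_j}\Bigr|=\prod_j|B'(a_j)|.
\end{equation}
Formulas equivalent to the next one are well known, see
\cite{BBH,LM}.

\begin{prop} \label{prop:formula}
If $b_j=\psi(a_j)$ for all $j$, then
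\[
\frac1\pi W_d(b)=-\log\det S_a+2I(\nu_a-d\cdot\mu)
+\sum_j\log|\psi'(a_j)|.
\]
\end{prop}
\begin{proof}
The function $B^{-1}\prod_j(\psi-b_j)$ is holomorphic and has no
zeros.  Hence $u_b\circ\psi=e^{ih}B/|B|$ with $h$ harmonic in $\D$,
and $\partial_\theta h=d\cdot m-|B'|$ on $\T$.  The gradient of the
phase of $u_b\circ\psi$ is $\nabla^\perp\log|B|+\nabla h$.  For small
$s$, the two summands are orthogonal in $L^2(\{|B|>s\})$, because
$\log|B|$ is constant on each boundary component.  Since $B$ has
degree $d$,
\[
\frac12\int_{\{|B|>s\}}|\nabla(u_b\circ\psi)|^2
=\pi d\log\frac1s+\frac12\int_\D|\nabla h|^2+o(1)
\]
as $s\to0$, and
$\frac12\int_\D|\nabla h|^2=2\pi\sum_{k\ge1}k|\hat h(k)|^2
=2\pi I(\nu_a-d\cdot\mu)$.

The Dirichlet integral is conformally invariant.  The component of
$\psi(\{|B|\le s\})$ containing $b_j$ lies between two disks about
$b_j$ of radii $(1\pm o(1))\,s\,|\psi'(a_j)/B'(a_j)|$, and
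$|\nabla u_b|=|z-b_j|^{-1}+O(1)$ near $b_j$.  Comparing with
\eqref{eqn:W} and using \eqref{eqn:cauchy} gives the formula.
\end{proof}

Let $c=(c_1,\dots,c_d)$ be a second tuple of distinct points of $\D$,
with Blaschke product $\Theta$.  The subspace
$K=H^2\ominus\Theta H^2$ of the Hardy space has the basis
$1/(1-\bar c_jz)$, $1\le j\le d$.  Its reproducing kernel is
\[
k_w(z)=\frac{1-\overline{\Theta(w)}\,\Theta(z)}{1-\bar wz}.
\]
Let $G_a=\bigl(k_{a_j}(a_i)\bigr)$ be the Gram matrix of
$k_{a_1},\dots,k_{a_d}$.  We will use the inequalities of Hadamard and
Fischer \cite{HJ}: the determinant of a positive definite matrix is at
most the product of the principal minors belonging to any partition of
the index set.

\begin{prop} \label{prop:det}
We have
\[
\frac{\det G_a}{\det S_a}=e^{-I(\nu_a-\nu_c)}
\le\prod_j\bigl(1-|\Theta(a_j)|^2\bigr).
\]
\end{prop}
\begin{proof}
The kernel $k_w$ is the orthogonal projection of $1/(1-\bar wz)$ to
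$K$.  Therefore $G_a=XS_c^{-1}X^*$, where
$X=\bigl(1/(1-a_i\bar c_j)\bigr)$.  By Cauchy's formula,
\[
\frac{\det G_a}{\det S_a}
=\prod_{i,j}\frac{(1-a_i\bar a_j)(1-c_i\bar c_j)}{|1-a_i\bar c_j|^2}
=\exp\Bigl(-\sum_{k\ge1}\frac1k
\Bigl|\sum_ja_j^k-\sum_jc_j^k\Bigr|^2\Bigr),
\]
which is the asserted equality.

Let $\Lambda$ be the diagonal matrix with entries $\Theta(a_j)$, and
let $T=S_a^{-1/2}\Lambda S_a^{1/2}$.  Since
$G_a=S_a-\Lambda S_a\Lambda^*$, the matrix
$1-TT^*=S_a^{-1/2}G_aS_a^{-1/2}$ is positive definite.  Choose an
orthonormal basis in which $T$ is triangular, with diagonal entries
$\Theta(a_j)$.  In this basis, the diagonal entries of $1-TT^*$ are at
most $1-|\Theta(a_j)|^2$.  Hadamard's inequality completes the proof.
\end{proof}

\section{The equilibrium measure and the reduced energy}
\label{sec:equilibrium}

The function $I(\,\cdot-\mu)$ on probability measures is weakly lower
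semicontinuous, and is strictly convex where it is finite.  So
$\sigma$ exists and is unique.  It has finite energy, hence no atoms.
The quadratic relation in the next proof is a standard device for
equilibrium measures, compare \cite{DKM}.

\begin{lem} \label{lem:density}
The measure $\sigma$ has a continuous density $\rho$.
\end{lem}
\begin{proof}
Up to a constant, $I(\sigma-\mu)=I(\sigma)+\int V\,d\sigma$ with $V$
real and smooth.  Push $\sigma$ forward by
$\theta\mapsto\theta+\eps\chi(\theta)$, with $\chi$ smooth, and
differentiate at $\eps=0$.  This gives
\[
\frac12\iint\bigl(\chi(\theta)-\chi(\theta')\bigr)
\cot\frac{\theta-\theta'}2\,d\sigma\,d\sigma=\int\chi V'\,d\sigma .
\]
By linearity, we may take $\chi=\chi_z=(x+z)/(x-z)$, where
$x=e^{i\theta}$ and $z\in\D$.  The integrand on the left is then
$-i(\chi_z(x)\chi_z(x')-1)$.  So $Q(z)=\int\chi_z\,d\sigma$ satisfies
$Q^2=1+2i\int\chi_zV'\,d\sigma$.  With $v(z)=V'(z/|z|)$, this reads
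\[
(Q-iv)^2=1-v^2+2i\int\chi_z(x)\bigl(V'(x)-v(z)\bigr)\,d\sigma(x).
\]
The last integrand is bounded for $\frac12\le|z|\le1$, and $\sigma$
has no atoms.  By dominated convergence, $(Q-iv)^2$ extends
continuously to $\T$.  The Poisson integral of $\sigma$ is
$\operatorname{Re}Q=|\operatorname{Re}(Q-iv)|$, which is a continuous
function of $(Q-iv)^2$.  It therefore extends continuously to $\T$ as
well.
\end{proof}

Let $U(z)=-\int\log|z-x|\,d(\sigma-\mu)(x)$.  This function is
harmonic in $\D$ and continuous on $\overline\D$.  Comparing $\sigma$
with $(1-\eps)\sigma+\eps\sigma'$, for probability measures $\sigma'$
with smooth density, shows that $U\ge\int U\,d\sigma$ on $\T$.  Hence
\[
\zeta=2\Bigl(U-\int U\,d\sigma\Bigr)
\]
is nonnegative on $\overline\D$, and vanishes on
$\overline\Sigma$, the support of $\sigma$.  The Fourier expansion of
$U$ gives
\begin{equation} \label{eqn:zeta}
\zeta(e^{-t}x)=\int_0^tP_s(m-\rho)(x)\,ds
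\qquad\text{for }x\in\overline\Sigma.
\end{equation}
Dividing by $t$ and letting $t\to0$, we obtain $m\ge\rho$ on $\Sigma$,
as asserted in the Introduction.

\begin{exm} \label{exm:GW}
Let $\Omega=\D$ and $\varphi=\theta+q\sin\theta$, so that
$m=1+q\cos\theta$.  If $0\le q\le1$, then $\rho=m$.  If $q>1$, then
$\sigma$ is the measure found by Gross and Witten \cite{GW}: we have
$\Sigma=\{m>q-1\}$ and $\rho=\sqrt{m^2-(q-1)^2}$ on $\Sigma$.  Toward
the ends of this arc, the rescaled spacing $2\pi/\rho$ of the row
tends to infinity, while its rescaled height $y$ tends to $1/(2q-2)$.
\end{exm}

We now split the energy around $\sigma$, in the manner of
\cite{SS1,SS2}.  Since $\zeta$ is harmonic,
$\int\zeta\,d\nu_a=\sum_j\zeta(a_j)$.  Expanding the quadratic form
$I$ gives
\[
I(\nu_a-d\cdot\mu)=d^2I(\sigma-\mu)+d\sum_j\zeta(a_j)
+I(\nu_a-d\cdot\sigma).
\]
Define the reduced energy by
\begin{equation} \label{eqn:F}
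F_d(a)=d\log d-\log\det S_a+2I(\nu_a-d\cdot\sigma)+2d\sum_j\zeta(a_j).
\end{equation}
Proposition \ref{prop:formula} then becomes
\begin{equation} \label{eqn:split}
\frac1\pi W_d(b)=2I(\sigma-\mu)\,d^2-d\log d+F_d(a)
+\sum_j\log|\psi'(a_j)|.
\end{equation}

\begin{thm} \label{thm:reduced}
Let $F_*=\int_\Sigma f_0\,d\sigma$.  For each $d$, let $a$ be a tuple
of distinct points $a_j=e^{-t_j/d}x_j$ of $\D$, labeled as in Theorem
\ref{thm:main}.
\begin{enumerate}
\item \label{item:red1}
We have $\inf F_d=F_*\,d+o(d)$.
\item \label{item:red2}
If $F_d(a)/d$ is bounded above, then
$\frac1d\sum_j\delta_{a_j}\to\sigma$ weakly on $\overline\D$.
\item \label{item:red3}
If $F_d(a)/d\to F_*$, then for every $\eps>0$, all but $o(d)$ of the
indices $j$ satisfy \eqref{eqn:crystal}.
\end{enumerate}
\end{thm}

\begin{rem} \label{rem:reduce}
Theorem \ref{thm:reduced} implies Theorem \ref{thm:main}.  Indeed,
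$\log|\psi'|$ is continuous on $\overline\D$.  So by
\eqref{eqn:split} and part \ref{item:red1}, configurations which
minimize either $W_d$ or $F_d$ up to $o(d)$ have $F_d(a)=O(d)$.  By
part \ref{item:red2}, the last sum in \eqref{eqn:split} is
$d\int\log|\psi'|\,d\sigma+o(d)$ for all of them.  Thus the two
minimization problems agree up to $o(d)$, and parts \ref{item:red1}
and \ref{item:red3} apply.
\end{rem}

\begin{rem} \label{rem:degree}
Only the measure $\mu$ enters the argument.  If $g$ has degree
$\ell\ge1$, Theorem \ref{thm:main} therefore holds for the boundary
data $g^n$, with $d=n\ell$ and $m=\varphi'/\ell$.
\end{rem}

\section{Preliminary results} \label{sec:prelim}

To use Proposition \ref{prop:det}, we need a tuple $c$ for which
$\nu_c$ is close to $d\cdot\sigma$.  Choose points
$\omega_j=e^{i\phi_j}\in\overline\Sigma$, $1\le j\le d$, in cyclic
order, which cut $\T$ into $d$ arcs of $\sigma$-measure $1/d$.  Each
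arc has length at least $2\pi/(d\max\rho)$.  The total variation of
$p_t$ on $\T$ is $4/\sinh t\le4/t$.  Comparing the value of $p_t$ at
an endpoint of each arc with its $\sigma$-average over that arc, we
get
\begin{equation} \label{eqn:quadrature}
\Bigl|\sum_jp_t(\theta-\phi_j)-d\cdot P_t\rho(\theta)\Bigr|\le\frac4t .
\end{equation}

\begin{lem} \label{lem:Theta}
There are tuples $c$, one for each $d$, whose Blaschke products
$\Theta$ have the following properties.
\begin{enumerate}
\item \label{item:Theta1}
$I(\nu_c-d\cdot\sigma)=o(d)$.
\item \label{item:Theta2}
$|\Theta'|/d\to\rho$ uniformly on $\T$.
\item \label{item:Theta3}
If $\xi\in\T$ depends on $d$ and tends to $x$, then
$\Theta(\xi e^{iz/d})/\Theta(\xi)\to e^{i\rho(x)z}$, locally uniformly
for $z\in\C$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $c_j=e^{-\delta}\omega_j$, with $\delta>0$ to be chosen.  Then
$|\Theta'(e^{i\theta})|=\sum_jp_\delta(\theta-\phi_j)$.  By
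\eqref{eqn:parseval} and \eqref{eqn:quadrature}, we have
$I(\nu_c-d\cdot P_\delta\sigma)\le16/\delta$.  Also,
\[
I(\sigma-P_\delta\sigma)=\delta\,E(\delta),\qquad\text{where}\quad
E(\delta)=\sum_{k\ge1}\frac{(1-e^{-k\delta})^2}{k\delta}\,
|\hat\rho(k)|^2 .
\]
Since $\rho\in L^2$, we have $E(\delta)\to0$ as $\delta\to0$.  Set
$\delta=N/d$, where $N=N(d)$ tends to infinity so slowly that
$N/d\to0$ and $N\,E(N/d)\to0$.  The triangle inequality for $\sqrt I$
gives \ref{item:Theta1}, and \eqref{eqn:quadrature} gives
\ref{item:Theta2}.

The derivative of $\log\Theta(e^{i\theta})$ is
$i\sum_jp_\delta(\theta-\phi_j)$, also for complex $\theta$ with
$|\operatorname{Im}\theta|<\delta$.  Expand it by \eqref{eqn:poisson}.
Replacing a real $\theta$ by $\theta+z/d$, with $|z|\le N/2$,
multiplies each of the positive terms of the sum by $1+O(|z|/N)$.  So
\ref{item:Theta3} follows from \ref{item:Theta2} by integration.
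\end{proof}

From now on, $\Theta$, $K$, $k_w$ and $G_a$ refer to these tuples $c$.
Since $1-|\Theta(w)|\le(1-|w|)\max_\T|\Theta'|$, there is a constant
$C\ge1$ such that
\begin{equation} \label{eqn:crude}
\|k_w\|^2=\frac{1-|\Theta(w)|^2}{1-|w|^2}
\le\min\Bigl(Cd,\ \frac1{1-|w|^2}\Bigr)\qquad\text{for }w\in\D.
\end{equation}

Hadamard's inequality for $G_a$ is sharp only for points on $\T$.  We
now change the inner product on $K$, without changing volumes, so that
it becomes asymptotically sharp for a row at height $y$.

Let $\xi_1,\dots,\xi_d\in\T$ be the solutions of $\Theta=1$, listed
counterclockwise starting from the point $1$.  The formula for the
kernel shows that the $k_{\xi_n}$ are orthogonal, with
$\|k_{\xi_n}\|^2=|\Theta'(\xi_n)|$.  So the vectors
$\be_n=k_{\xi_n}/\|k_{\xi_n}\|$ form an orthonormal basis of $K$,
known as Clark's basis \cite{Cl}.  Put $\alpha=\rho y$ on $\Sigma$,
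and $\alpha=0$ elsewhere.  Then $\alpha$ is continuous on $\Sigma$,
and $0\le\alpha\le\frac12\log3$.  Define a Hermitian operator $H$ on
$K$ by
\[
\langle H\be_n,\be_l\rangle=\sqrt{\alpha(\xi_n)\alpha(\xi_l)}
\int_0^1(2r-1)\,e^{2\pi i(l-n)r}\,dr,
\]
and set $A=e^H$.

\begin{lem} \label{lem:A}
We have $\det A=1$ and $\|A\|\le\sqrt3$.  Suppose that $\xi\in\T$
tends to $x\in\Sigma\setminus\{1\}$, and that $z_d\to z$ and
$z'_d\to z'$, with $\operatorname{Im}z_d>0$ and
$\operatorname{Im}z'_d>0$.  Then the points $w=\xi e^{iz_d/d}$ and
$w'=\xi e^{iz'_d/d}$ satisfy
\[
\frac1d\langle Ak_w,k_{w'}\rangle\longrightarrow
\rho\int_0^1\exp\bigl(\alpha(2r-1)+i\rho(z'-\bar z)r\bigr)\,dr,
\]
where $\rho$ and $\alpha$ are evaluated at $x$.
\end{lem}
\begin{proof}
Given an index $n_0$, identify $K$ with a subspace of $L^2(0,1)$ by
sending $\be_{n_0+n}$ to $e^{-2\pi inr}$.  Let $M$ be multiplication
by $2r-1$.  Let $D$ be the operator which multiplies $e^{-2\pi inr}$
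by $\sqrt{\alpha(\xi_{n_0+n})}$ if $1\le n_0+n\le d$, and by zero
otherwise.  Then $H$ is the restriction of $DMD$ to $K$.  So
$\|H\|\le\frac12\log3$.  The diagonal entries of $H$ vanish, so
$\det A=1$.

By Lemma \ref{lem:Theta}.\ref{item:Theta2}, the points $\xi_n$ near
$\xi$ have angular spacing $(2\pi+o(1))/(\rho d)$.  Let $\xi_{n_0}$ be
one nearest to $\xi$.  The asserted limit is unchanged by a common
real translation of $z$ and $z'$.  So, passing to subsequences, we may
assume that $\xi=\xi_{n_0}$.  Since $x\in\Sigma\setminus\{1\}$, both
$n_0$ and $d-n_0$ tend to infinity.  Hence $D\to\sqrt{\alpha(x)}$
strongly, and $e^{DMD}\to e^{\alpha(x)M}$ strongly.

By Lemma \ref{lem:Theta}.\ref{item:Theta3},
\[
\frac1{\rho d}\,k_{\xi e^{iz/d}}(\xi e^{iz'/d})\longrightarrow
\frac{1-e^{i\rho(z'-\bar z)}}{-i\rho(z'-\bar z)}
=\int_0^1e^{i\rho(z'-\bar z)r}\,dr .
\]
Both sides are holomorphic in $(\bar z,z')$.  By the maximum
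principle, the convergence is locally uniform across $z'=\bar z$ too.
Evaluating at the points $\xi_{n_0+n}$ shows that each Fourier
coefficient of $k_w/\sqrt{\rho d}\in L^2(0,1)$ tends to that of
$e^{-i\rho\bar zr}$.  Evaluating at $w$ shows that the norms converge
as well.  Therefore $k_w/\sqrt{\rho d}\to e^{-i\rho\bar zr}$ in
$L^2(0,1)$.  The same holds for $w'$ and $z'$, and the lemma follows.
\end{proof}

The two determinant inequalities will reduce the lower bound to an
inequality in one variable.  For $x\in\Sigma$ and $0<t<\infty$, define
\begin{equation} \label{eqn:L}
L(x,t)=2(m-\rho)t-\log\Bigl((1-e^{-2\rho t})\,
\rho\int_0^1e^{\alpha(2r-1)-2\rho tr}\,dr\Bigr),
\end{equation}
and set $L(x,0)=L(x,\infty)=\infty$.

\begin{lem} \label{lem:scalar}
We have $L(x,t)\ge f_0(x)$, with equality if and only if $t=y(x)$.
\end{lem}
\begin{proof}
At $t=y$, the integral in \eqref{eqn:L} is $e^{-\alpha}$, so
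$L(x,y)=f(x,y)=f_0(x)$.  For $t\in(0,\infty)$ different from $y$, put
\[
\kappa=\frac{2(m-\rho)}\rho\ge0,\qquad v=\rho t-\alpha\ne0,\qquad
s=\frac{1-e^{-2v}}2 .
\]
By \eqref{eqn:y}, we have $2/(e^{2\alpha}-1)=1+\kappa$.  Hence
$(1-e^{-2\rho t})/(1-e^{-2\alpha})=1+(1+\kappa)s$, and
\[
e^{f_0-L}=\bigl(1+(1+\kappa)s\bigr)\,e^{-\kappa v}\,\frac sv .
\]
The first factor is positive, so $1+s>0$.  Since $s\le v$,
Bernoulli's inequality gives
$1+(1+\kappa)s\le(1+s)^{1+\kappa}\le(1+s)e^{\kappa v}$.  Finally,
$2s<1$ and $s\ne0$, so
\[
\frac vs=\int_0^1\frac{dr}{1-2sr}>\int_0^1(1+2sr)\,dr=1+s .
\]
Together, these give $e^{f_0-L}<1$.
\end{proof}

\section{Proof of Theorem \ref{thm:reduced}} \label{sec:proof}

We begin by computing the energy of a single row of prescribed height.

\begin{prop} \label{prop:upper}
Let $\tau:\T\to(0,\infty)$ be continuous, and let
$a_j=e^{-\tau(\omega_j)/d}\omega_j$.  Then
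$F_d(a)/d\to\int_\Sigma f(x,\tau(x))\,d\sigma(x)$.  Consequently,
$\limsup(\inf F_d)/d\le F_*$.
\end{prop}
\begin{proof}
By \eqref{eqn:cauchy}, we have $d\log d-\log\det S_a=\sum_jq_j$, where
\[
q_j=\log\bigl(d(1-|a_j|^2)\bigr)+\frac12\sum_{i\ne j}
\log\Bigl(1+\frac{(1-|a_i|^2)(1-|a_j|^2)}{|a_i-a_j|^2}\Bigr).
\]
The gaps between the $\omega_j$ are bounded below by a constant times
$1/d$.  So the term with $i\equiv j+n\pmod d$, $0<|n|\le d/2$, is
$O(n^{-2})$, and the $q_j$ are bounded.  If $\omega_j\to x\in\Sigma$,
then $d(\phi_{j+n}-\phi_j)\to2\pi n/\rho$ for each $n$, and
\[
q_j\longrightarrow\log2\tau+\sum_{n\ge1}
\log\Bigl(1+\frac{\rho^2\tau^2}{\pi^2n^2}\Bigr)
=\log\frac{2\sinh\rho\tau}\rho .
\]
By \eqref{eqn:zeta}, the numbers $2d\,\zeta(a_j)$ are also bounded,
and they tend to $2(m-\rho)\tau$ when $\omega_j\to x\in\Sigma$.  The
$\omega_j$ are equidistributed with respect to $\sigma$.  So the
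averages over $j$ of these two quantities tend to the
$\sigma$-integrals of their limits.

For the remaining term of \eqref{eqn:F}, formula \eqref{eqn:parseval}
gives
\[
\frac1dI(\nu_a-d\cdot\sigma)=\int_0^\infty\!\!\int_\T R^2\,d\la\,dt,
\qquad
R=\frac1d\sum_jp_{(t+\tau(\omega_j))/d}(\theta-\phi_j)
-P_{t/d}\,\rho(\theta).
\]
By \eqref{eqn:poisson}, the ratio $p_{s'}/p_s$ lies between $s/s'$ and
$s'/s$.  Compare the summands of $R$ with $p_{t/d}$ if $t\ge1$, and
with $p_{1/d}$ if $t\le1$.  Then \eqref{eqn:quadrature} yields
$R=O(1/(1+t))$.  So it suffices to find the limit of the inner
integral for fixed $t$.

The first term of $R$ is the density of a probability measure which
tends weakly to $\sigma$, and so is the second.  The set
$\T\setminus\Sigma$ is closed and $\sigma$-null, and $R$ is bounded.
Hence the integral of $R^2$ over this set tends to zero.  For
$x=e^{i\theta}\in\Sigma$, let $\beta(\theta)$ be $d$ times the
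$\sigma$-measure of the arc from $\omega_1$ to $x$.  By
\eqref{eqn:poisson} and the lower bound on the gaps,
\[
R=\sum_{n\in\Z}\frac{2(t+\tau)}{(t+\tau)^2+4\pi^2(\beta-n)^2/\rho^2}
-\rho+o(1)
=\rho\,\bigl(p_{\rho(t+\tau)}(2\pi\beta)-1\bigr)+o(1).
\]
Up to a constant, $\beta$ is $d$ times a fixed $C^1$ function whose
derivative is positive on $\Sigma$.  In the limit, we may therefore
average over $\beta$ modulo $1$.  This gives
\[
\int_\T R^2\,d\la\longrightarrow
\int_\Sigma2\rho^2\sum_{k\ge1}e^{-2k\rho(t+\tau)}\,d\la .
\]
Integrating in $t$, we get
$\frac1dI(\nu_a-d\cdot\sigma)\to
-\int_\Sigma\log(1-e^{-2\rho\tau})\,d\sigma$.  The first assertion now
follows from
\[
\log\frac{2\sinh\rho\tau}\rho+2(m-\rho)\tau-2\log(1-e^{-2\rho\tau})
=f(x,\tau).
\]

For the second, take
$\tau_\eps=\frac12\int_{-1}^1(2|m|+\eps+s\rho)^{-1}\,ds$.  This
function is continuous and positive on $\T$, since $\rho\le|m|$.  On
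$\Sigma$, it increases to $y$ as $\eps\downarrow0$.  So
$f(x,\tau_\eps(x))$ decreases to $f_0(x)$, and its integral tends to
$F_*$.
\end{proof}

The rest of Theorem \ref{thm:reduced} comes from a lower bound which
holds for arbitrary configurations.

\begin{proof}[Proof of Theorem \ref{thm:reduced}.\ref{item:red2}]
Put $J=I(\nu_a-\nu_c)$ and $J'=I(\nu_a-d\cdot\sigma)$.  By Lemma
\ref{lem:Theta}.\ref{item:Theta1}, we have
$\sqrt J-\sqrt{J'}=o(\sqrt d)$.  In particular,
$J\le\frac32J'+o(d)$.  By the equality in Proposition \ref{prop:det},
\begin{equation} \label{eqn:FG}
F_d(a)=d\log d-\log\det G_a+2J'-J+2d\sum_j\zeta(a_j).
\end{equation}
Fix $r<1$, and let $N_r$ be the number of indices with $|a_j|\le r$.
Hadamard's inequality for $G_a$, together with \eqref{eqn:crude} and
$\zeta\ge0$, gives
\[
F_d(a)\ge-d\log C+N_r\log\bigl(d(1-r^2)\bigr)+\tfrac12J'-o(d).
\]
Since $F_d(a)/d$ is bounded above, it follows that $N_r=o(d)$ and
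$J'=O(d)$.  The latter implies that
$\frac1d\sum_ja_j^k\to\int x^k\,d\sigma$ for every $k\ge1$.  So every
weak limit of $\frac1d\sum_j\delta_{a_j}$ is supported on $\T$, and
has the same Fourier coefficients as $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduced}.\ref{item:red1}]
By Proposition \ref{prop:upper}, it is enough to prove that
$\liminf F_d(a)/d\ge F_*$ whenever $F_d(a)/d$ is bounded above.  In
that case $J'=O(d)$, as just shown, so $2J'-J=J+o(d)$.

Let $\widehat G$ be the Gram matrix of the vectors $A^{1/2}k_{a_j}$,
each normalized to unit length.  These are $d$ vectors in a space of
dimension $d$, and $\det A=1$.  Hence
\[
\det G_a=\det\widehat G\,\prod_j\langle Ak_{a_j},k_{a_j}\rangle,
\qquad 0<\det\widehat G\le1 .
\]
Insert this in \eqref{eqn:FG}, and bound $J$ from below by the
inequality in Proposition \ref{prop:det}.  We obtain
\begin{equation} \label{eqn:lower}
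F_d(a)\ge\sum_jL_d(x_j,t_j)-\log\det\widehat G-o(d),
\end{equation}
where, for $w=e^{-t/d}x$,
\[
L_d(x,t)=2d\,\zeta(w)
-\log\Bigl(\bigl(1-|\Theta(w)|^2\bigr)\,
\frac{\langle Ak_w,k_w\rangle}d\Bigr).
\]

By \eqref{eqn:crude} and Lemma \ref{lem:A}, the functions $L_d$ are
bounded below on $\T\times[0,\infty]$, uniformly in $d$.  Along any
sequence of points tending to $(x,t)$ with
$x\in\Sigma\setminus\{1\}$, they tend to $L(x,t)$.  For $t<\infty$,
this follows from \eqref{eqn:zeta}, Lemma
\ref{lem:Theta}.\ref{item:Theta3}, and Lemma \ref{lem:A} with
$z=z'=it$.  For $t=\infty$, it follows from \eqref{eqn:crude}.

Pass to any subsequence along which the measures
$\frac1d\sum_j\delta_{(x_j,t_j)}$ converge on the compact space
$\T\times[0,\infty]$, and call the limit $\Pi$.  By part
\ref{item:red2}, the first marginal of $\Pi$ is $\sigma$.  In
particular, $x\in\Sigma\setminus\{1\}$ almost everywhere.
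Skorokhod's representation theorem and Fatou's lemma, followed by
Lemma \ref{lem:scalar}, give
\begin{equation} \label{eqn:fatou}
\liminf\frac1d\sum_jL_d(x_j,t_j)\ge\int L\,d\Pi
\ge\int_\Sigma f_0\,d\sigma=F_* .
\end{equation}
With \eqref{eqn:lower}, this is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduced}.\ref{item:red3}]
Suppose that $F_d(a)/d\to F_*$.  Then \eqref{eqn:lower} and
\eqref{eqn:fatou} have two consequences.  First, by Lemma
\ref{lem:scalar}, every limit $\Pi$ as above is concentrated on the
graph $t=y(x)$.  Second, $\log\det\widehat G=o(d)$.  Apply Fischer's
inequality to the pairs $\{1,2\},\{3,4\},\dots$, and again to the
pairs $\{2,3\},\{4,5\},\dots$.  Writing $n_j=|\widehat G_{j,j+1}|$,
with indices modulo $d$, we get
\[
\sum_jn_j^2\le1-2\log\det\widehat G=o(d).
\]

Let $s_j=d(\theta_{j+1}-\theta_j)$, and let $\gamma_j$ be $d$ times
the $\sigma$-measure of the arc $[\theta_j,\theta_{j+1}]$.  Then
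$\sum_j\gamma_j=d$.  Consider the empirical measures of the $d$ points
\[
(x_j,t_j,t_{j+1},s_j,\gamma_j,n_j)\in\T\times[0,\infty]^4\times[0,1],
\]
and let $\widetilde\Pi$ be any subsequential limit.  Denote the
coordinates by $(x,t,t',s,\gamma,n)$.  Since
$\sum_j|x_{j+1}-x_j|\le2\pi$, the pairs $(x,t)$ and $(x,t')$ have the
same distribution under $\widetilde\Pi$.  So, almost everywhere,
\begin{equation} \label{eqn:good}
x\in\Sigma\setminus\{1\},\qquad t=t'=y(x),\qquad n=0 .
\end{equation}

Take a point of the support of $\widetilde\Pi$ which satisfies
\eqref{eqn:good} and has $\gamma<\infty$.  It is a limit of points of
the empirical measures.  Since $\rho$ is continuous and positive near
$x$, we have $s=2\pi\gamma/\rho(x)$.  Now apply Lemma \ref{lem:A} with
$z=iy$ and $z'=s+iy$, and also to the two corresponding norms.  This
gives
\[
0=n=\Bigl|\int_0^1e^{2\pi i\gamma r}\,dr\Bigr|,
\]
so $\gamma$ is a positive integer.

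Thus $\gamma\ge1$ almost everywhere.  On the other hand,
$\int\gamma\,d\widetilde\Pi\le1$ by lower semicontinuity.  Therefore
$\gamma=1$ and $s=2\pi/\rho(x)$ almost everywhere.  The conditions
\eqref{eqn:crystal} define an open set, and we have shown that it has
full measure for every limit $\widetilde\Pi$.  Hence the proportion of
indices which satisfy them tends to one.
\end{proof}

\end{document}
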